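\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\dd}{^{\vee\vee}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
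\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[Moduli schemes for slope-semistable sheaves]{Compact moduli schemes for slope-semistable sheaves and their points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greb and Toma constructed a projective moduli space for slope-semistable sheaves on a complex projective manifold, which classifies families over weakly normal varieties, and they conjectured a description of its points. We prove this conjecture: a point is a polystable reflexive sheaf together with a connected component of a fibre of its Quot-to-Chow morphism. We also remove weak normality from their theorem. There is a projective moduli scheme for families over arbitrary base schemes, and the determinant line bundle itself descends to an ample line bundle on it. These results hold in every characteristic. For a single polarisation they hold for pure sheaves on any projective scheme.
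\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In dimension greater than one, slope-semistable sheaves do not in general have a moduli space in the sense of Geometric Invariant Theory. On a smooth complex projective surface, the work of Le Potier \cite{LP}, Li \cite{Li}, and Huybrechts and Lehn \cite[Chap.~8]{HL} provides a substitute, with two basic features.

(i) It is a projective scheme, defined by a determinant line bundle, and every flat family of slope-semistable sheaves has a classifying morphism to it.

(ii) Its points are known. They are pairs of a polystable vector bundle and an effective zero-cycle, as in the Donaldson--Uhlenbeck compactification.

Greb and Toma \cite{GT} extended the construction to complex projective manifolds of any dimension, and Pavel \cite{Pa} extended it to pure sheaves on such manifolds. For sheaves of dimension at least three, each of the two features was obtained only in part.

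(i) The classifying morphisms are defined only for families over weakly normal varieties. Whether this can be relaxed is left open in \cite[Sect.~1.1]{GT}; see also \cite[Sect.~1.1]{GSTW}. Moreover, only an unspecified power $N$ of the determinant line bundle is shown to descend.

(ii) The points are not determined. A point gives a polystable reflexive sheaf $F$ and a cycle $C$ of codimension two \cite[Thm.~5.5]{GT}, and each connected component of the fibre over $C$ of the Quot-to-Chow morphism of $F$ is contracted to a point \cite[Prop.~5.8]{GT}. Greb and Toma conjectured in \cite[Sect.~1.1]{GT} that different components give different points. This possibility of further identifications also remains open in \cite{GSTW} and \cite{Pa}.

\subsection{Main results}
We solve both problems, over an algebraically closed field $k$ of any characteristic. Let $X$ be a projective $k$-scheme with a very ample line bundle $\cO_X(1)$, and let $d\ge2$. We treat two settings together.

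\begin{itemize}
\item[(A)] $X$ is smooth and irreducible of dimension $d$, and $H_1,\dots,H_{d-1}$ are arbitrary ample divisors. We fix $c\in K(X)_{num}$ of rank $r>0$ and $\Lambda\in\Pic(X)$. Then $\cM$ is the stack of flat families of $(H_1,\dots,H_{d-1})$-semistable torsion-free sheaves of class $c$ whose determinant is isomorphic to $\Lambda$ locally on the base.
\item[(B)] $X$ is arbitrary and $\cO_X(H_i)=\cO_X(1)$ for all $i$. We fix a polynomial $P(m)=rm^d/d!+\dots$ of degree $d$. Then $\cM$ is the stack of flat families of slope-semistable pure sheaves with Hilbert polynomial $P$.
\end{itemize}
Over $\mathbb C$, case (A) is the setting of \cite{GT}, and case (B) contains the setting of \cite{Pa}. In $K(X)$ put
\[
h=1-[\cO_X(-1)],\qquad h_i=1-[\cO_X(-H_i)],\qquad \eta=h_1\cdots h_{d-1}.
\]
Let $z=[\cO_x]$ be the class of a point in case (A), and let $z=h^d$ in case (B). With $E$ any sheaf in $\cM$, consider the class and the determinant line bundles
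\[
u=-r\eta+\chi(E\cdot\eta)\,z,\qquad \cL_t=\lambda(u+t\,h^{d+1})\in\Pic(\cM),\quad t\in\mathbb Z .
\]
In case (A) we have $h^{d+1}=0$, so $\cL_t$ does not depend on $t$, and it is the line bundle used in \cite{GT}. In case (B) the extra term accounts for the motion of the support.

A \emph{triple} $(F,C,Z)$ consists of
\begin{itemize}
\item a polystable reflexive sheaf $F$ of dimension $d$, up to isomorphism,
\item an effective $(d-2)$-cycle $C$ on $X$, possibly zero, and
\item a connected component $Z$ of the locus $\Quot(F)_C$ of those quotients of $F$ that have dimension at most $d-2$ and associated $(d-2)$-cycle $C$.
\end{itemize}
Let $E$ be semistable, and let $\gr E$ be the graded sheaf of a Jordan--H\"older filtration with pure factors. We let $\gamma(E)$ be the triple in which $F$ is the reflexive hull of $\gr E$, $C$ is the cycle of $F/\gr E$, and $Z$ contains $F\to F/\gr E$. It does not depend on the filtration, by Lemma~\ref{lem:gamma}.

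\begin{mainthm}
In both cases there are a projective $k$-scheme $M$ and a surjective morphism $\Phi\colon\cM\to M$ with the following properties.
\begin{enumerate}
\item For all $t\gg0$ there is an ample line bundle $L_t$ on $M$ with $\Phi^*L_t\cong\cL_t$, and
\[
M=\Proj\bigoplus_{m\ge0}H^0(\cM,\cL_t^{m}).
\]
\item Two sheaves $E,E'\in\cM(k)$ satisfy $\Phi(E)=\Phi(E')$ if and only if $\gamma(E)=\gamma(E')$. Thus $M(k)$ is the set of all triples $(F,C,Z)$ such that the kernels of the quotients in $Z$ belong to $\cM$.
\item Let $\Psi\colon\cM\to M'$ be a morphism to a $k$-scheme such that $\Psi(E)$ depends only on $\gamma(E)$. Then $\Psi=\psi\circ\Phi$ for a unique $\psi\colon M\to M'$. The hypothesis holds if $M'$ is projective and $\Psi^*L'\cong\cL_t^{N'}$ for an ample line bundle $L'$, and in that case $\psi^*L'\cong L_t^{N'}$.
\item The coarse moduli scheme of the stable reflexive sheaves in $\cM$ is an open subscheme of $M$.
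\end{enumerate}
\end{mainthm}

In particular, every family over every base scheme has a classifying morphism to $M$. Properties (2) and (3) say that $M$ is the coarse moduli scheme for the equivalence relation defined by $\gamma$. They determine $M$ uniquely, without reference to a line bundle.

\begin{maincor}
In case \textup{(A)} with $k=\mathbb C$, the moduli space $M^{\mu ss}$ of Greb and Toma is the weak normalisation of $M$. The integer $N$ in their Main Theorem equals $1$. Two sheaves define the same point of $M^{\mu ss}$ if and only if they have the same triple, so their conjecture holds.
\end{maincor}

On a smooth surface the fibres of the Quot-to-Chow morphism are connected \cite{EL}, and one recovers the description by pairs. From dimension three on, the entry $Z$ is needed; see Example~\ref{ex:abelian}. We do not treat multipolarisations on singular schemes.

Two other constructions are close to ours. Pavel and Toma \cite{PTo} obtained, in characteristic zero, a good moduli space for the open substack on which $\gr E$ is reflexive. Pavel and Tajakka \cite{PTa} proved semiampleness of a determinant line bundle on a stack of complexes on a complex threefold.

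\subsection{Methods employed in the proof}
As in \cite{LP,Li,GT}, sections of determinant line bundles come from complete intersection curves. On the curves we use theta functions in the manner of Faltings \cite{Fa}, in the form given by \'Alvarez-C\'onsul and King \cite{AK}. A flat family need not remain flat on a given curve, and this is what leads to weak normality in \cite{GT}. We let the curve vary. For each sheaf, the bad curves have codimension at least two in a smooth parameter space. Sections therefore extend across the bad locus, whatever the singularities of $\cM$ are. The scheme $M$ is then obtained by Stein factorisation, as in \cite{Pa}.

Part (2) needs two further steps. First, the fibres of $\Phi$ are connected. This is not a formal consequence of $\Phi_*\cO_\cM=\cO_M$, because $\cM$ is not separated: the projective line with a doubled point already gives a counterexample. We prove it by combining flattening with Langton's lattices \cite{Lt}. Second, $\gamma$ is constant along curves in a fibre. The difficulty is that the limit of a Jordan--H\"older filtration may have factors that are not pure. We replace the given family by one whose filtration has good limits, and compare the two by lattices again.

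\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects the results we use on semistability and theta functions. Section~\ref{sec:semiample} proves semiampleness. In Section~\ref{sec:construction} we construct $M$ and show that $\Phi$ has connected fibres. Section~\ref{sec:geometry} determines the points of $M$ and deduces the remaining assertions.

\section{Preliminaries}\label{sec:prelim}

Sheaves are coherent, and they are defined over $k$ unless another field is mentioned. Over an extension field, (semi)stability means geometric (semi)stability. We assume that $\cM$ is not empty.

\subsection{Grothendieck groups and determinants}
Let $K(X)$ be the Grothendieck ring of vector bundles on $X$. A flat family $\cE$ on $S\times X$ and a class $w\in K(X)$ define the line bundle $\lambda_\cE(w)=\det R\,\mathrm{pr}_{S*}(\cE\otimes w)$ on $S$. It is additive in $w$ and in exact sequences of families, and it commutes with base change \cite{KM}, \cite[Sect.~8.1]{HL}. For the universal family on $\cM$ we write $\lambda(w)$. Put
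\[
\cC=\lambda(h^{d+1}),\qquad\text{so that}\qquad \cL_t=\cL_0\otimes\cC^{t}.
\]

Let $J\subset K(X)$ be the subgroup generated by the classes of points in case (A), and by the $h^j$ with $j\ge d$ in case (B). The classes $h$ and $h_i$ are nilpotent, and every product of at least $d$ of them lies in $J$. Given positive integers $a_1,\dots,a_{d-1}$, we write $a=\prod a_i$ and $y=\prod\bigl(1-[\cO_X(-a_iH_i)]\bigr)$. Expanding in $h$ and the $h_i$ gives
\begin{equation}\label{eq:y}
y\cdot[\cO_X(m)]\equiv a\,\eta \pmod J\qquad\text{for all } m\in\mathbb Z .
\end{equation}

\subsection{Semistability}
For a sheaf $E$ of dimension $d$ set $r(E)=\chi(E\cdot z)$ and $\mu(E)=\chi(E\cdot\eta)/r(E)$. Thus $r(E)$ is the rank in case (A) and the multiplicity in case (B), and $\mu$ differs from the usual slope by a constant. The sheaf $E$ is \emph{semistable} if it is pure and $\mu(E')\le\mu(E)$ for all $E'\subset E$ with $0<r(E')<r(E)$. It is \emph{stable} if these inequalities are strict. It is \emph{polystable} if it is a direct sum of stable sheaves of one slope. The factors of a Jordan--H\"older filtration are always taken to be stable, hence pure.

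We call a sheaf \emph{small} if it has dimension at most $d-2$. For a sheaf $T$ of dimension at most $d-1$ we have $\chi(T\cdot\eta)\ge0$, with equality exactly when $T$ is small. It follows that a non-zero map from a stable sheaf to a semistable sheaf of the same slope is injective, and that its cokernel is small if the target is stable.

For $E$ pure of dimension $d$, we write $E\dd$ for its reflexive hull in the sense of \cite[Sect.~1.1]{HL}, computed in an ambient projective space. In case (A) this is the double dual. The hull is a pure $\cO_X$-module satisfying $S_2$, and it contains $E$ with small quotient. An inclusion with small cokernel induces an isomorphism of hulls. We call $E$ \emph{reflexive} if $E=E\dd$.

Let $s=(s_1,\dots,s_l)$ be a sequence of sections of very ample line bundles, with zero scheme $Y_s$. We call $s$ \emph{$E$-regular} if each $s_i$ is a non-zero-divisor on $E/(s_1,\dots,s_{i-1})E$. We shall use the following fact \cite[Lem.~1.1.12, Cor.~1.1.14]{HL}: if $E$ is pure of dimension at least two, then a general section is $E$-regular, the restriction of $E$ to its zero scheme is pure, and this restriction satisfies $S_2$ if $E$ does.

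\begin{prop}[Restriction]\label{prop:restriction}
Let $E$ be stable. For all $a_1\gg0$ and general $D\in|a_1H_1|$, the sheaf $E|_D$ is stable. In case \textup{(A)} this refers to $(H_2|_D,\dots,H_{d-1}|_D)$. In case \textup{(B)} we regard $E|_D$ as a sheaf of dimension $d-1$ on $X$.
\end{prop}

\begin{proof}
Case (A) is \cite[Thm.~5.2]{La}. Over $\mathbb C$, case (B) was proved by Pavel \cite{Pa}, using Langer's method. We give a version of that argument for all characteristics. In this proof write $a=a_1$ and $r=r(E)$.

For a sheaf $G$ of dimension at most $d$, expand
\[
\Pi_G(m):=\chi\bigl(G(m)\cdot h^{d-2}\bigr)=\tfrac12 r(G)(m-m_0)^2+b(G)(m-m_0)+e(G),
\]
where $m_0\in\mathbb Q$ is fixed by $b(E)=0$. If $\dim G=d$, then $b(G)/r(G)=\mu(G)-\mu(E)$. If $\dim G=d-1$, then $b(G)$ is its multiplicity, and $e(G)/b(G)$ is its slope up to an additive constant.

There is a constant $c_0\ge0$ such that
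\begin{equation}\label{eq:bog}
\min\Pi_G=e(G)-\frac{b(G)^2}{2r(G)}\le c_0
\end{equation}
for all semistable $G$ of dimension $d$ with $r(G)\le r$. Indeed, twisting does not change the minimum and passing to the hull does not decrease it. So we may assume that $G$ satisfies $S_2$ and that $0\le\mu(G)<1$. By \cite[Thm.~4.4]{La}, the semistable $S_2$ sheaves whose first two Hilbert coefficients are fixed, and whose third is bounded below, form a bounded family. Hence those $G$ with $\min\Pi_G\ge0$ form a bounded family, which gives \eqref{eq:bog}.

For general $D$ the sheaf $E|_D$ is pure, with $b=ra$ and $e=-ra^2/2$. Suppose that it is not stable. Then it has a quotient $T$ with $0<b(T)<ra$ and $e(T)\le-a\,b(T)/2$. By Bertini's theorem, $D$ meets each irreducible component of $\Supp E$ in an irreducible and generically reduced scheme. Hence $b(T)=aj$ for an integer $j$ with $0<j<r$. The kernel $G$ of $E\to T$ satisfies
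\[
E(-a)\subset G\subset E,\qquad b(G)=-aj,\qquad e(G)\ge e(E)+a^2j/2 .
\]
Let $G_i$ be its Harder--Narasimhan factors, and put $\nu_i=b(G_i)/r(G_i)$ and $\varepsilon=1/r^2$. Since $G\subset E$, we have $\nu_i\le0$. We also have $\nu_i\ge-a+\varepsilon$. If $G$ is semistable, this follows from $j<r$. Otherwise the last factor has multiplicity less than $r$ and receives a generically surjective map from the stable sheaf $E(-a)$, which gives the bound. Therefore $\nu_i^2\le(a-\varepsilon)(-\nu_i)$, and \eqref{eq:bog} yields
\[
e(E)+\tfrac12a^2j\le e(G)\le \tfrac12\sum r(G_i)\nu_i^2+rc_0\le\tfrac12(a-\varepsilon)aj+rc_0 .
\]
This is impossible for large $a$.
\end{proof}

\begin{rem}\label{rem:curve}
Given finitely many stable sheaves, choose successively, for $i=1,\dots,d-1$, any sufficiently large $a_i$ and a general $s_i\in H^0(X,\cO_X(a_iH_i))$. Then $s$ is regular for these sheaves, and their restrictions to $Y_s$ are stable one-dimensional sheaves. In case (A), $Y_s$ is a smooth irreducible curve.

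Suppose that $s$ is regular for the Jordan--H\"older factors of a semistable sheaf $E$, and that their restrictions to $Y_s$ are stable. Then $s$ is $E$-regular, and the filtration restricts to a filtration of $E|_{Y_s}$. Its factors have equal slopes by \eqref{eq:y}, since $\chi(G\cdot w)/r(G)$ does not depend on $G$ for $w\in J$. So $E|_{Y_s}$ is semistable, and the restricted filtration is a Jordan--H\"older filtration.
\end{rem}

\begin{prop}[Openness and boundedness]\label{prop:bounded}
Semistability and stability are open conditions in flat families. The sheaves in $\cM$ form a bounded family.
\end{prop}

\begin{proof}
For case (B) see the proof of \cite[Prop.~2.3.1]{HL} and \cite[Thm.~4.4]{La}. Case (A) is also known, cf.~\cite{GT,MPT}; we recall why it holds in any characteristic. A torsion-free sheaf is (semi)stable if and only if its restriction to the general curve $Y_s$ of some multidegree is (semi)stable. So openness follows from openness on curves.

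For boundedness we use induction on $d$, starting with curves. By \cite[Cor.~5.4]{La} there is one integer $a_1$, with $a_1H_1$ very ample, such that every $E\in\cM(k)$ has semistable restriction to the geometric generic member $D$ of $|a_1H_1|$. These restrictions form a bounded family by induction. Hence $h^0(E)\le\sum_{j\ge0}h^0(E|_D(-jD))$ is bounded, and Kleiman's criterion \cite[Thm.~1.7.8]{HL} applies.
\end{proof}

Consequently $\cM=[R/\bG]$, where $R$ is a locally closed subscheme of a Quot scheme and $\bG$ is a general linear group. We use $R$ with its natural scheme structure, which need not be reduced.

\subsection{Theta functions of one-dimensional sheaves}
Let $Y$ be a projective scheme with a very ample line bundle $\cO_Y(1)$, and let $P'$ be a linear Hilbert polynomial. For $m\gg n\gg0$ consider maps
\[
\delta\colon\cO_Y(n)^{\oplus\alpha}\to\cO_Y(m)^{\oplus\beta},\qquad \alpha P'(n)=\beta P'(m)>0 .
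\]
We call $(\alpha,\beta)$ the size of $\delta$. For a semistable sheaf $G$ with Hilbert polynomial $P'$, put $\theta_\delta(G)=\det H^0(G\otimes\delta)$.

\begin{prop}\label{prop:theta}
For all $m\gg n\gg0$ the following holds.
\begin{enumerate}
\item There are $\delta_0,\dots,\delta_l$ of one size such that $G\mapsto(\theta_{\delta_0}(G):\dots:\theta_{\delta_l}(G))$ is a well-defined injective map on the set of S-equivalence classes of semistable sheaves with Hilbert polynomial $P'$.
\item For each such $G$ and every $\nu\gg0$, there is a map $\delta$ of size $(\nu P'(m),\nu P'(n))$ with $\theta_\delta(G)\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is the theorem of \'Alvarez-C\'onsul and King \cite[Sects.~7.1 and 7.3]{AK}, which holds in every characteristic.

For $\nu=1$, the maps $H^0(G\otimes\delta)$ form a linear space $\mathcal X$ of square matrices. For arbitrary $\nu$ they form the space $\mathcal X\otimes\mathrm{Mat}_{\nu\times\nu}$. Taking direct sums of a suitable $\delta_j$, we see that this space contains an invertible matrix for some $\nu$. By a theorem of Derksen and Makam \cite[Thm.~1.8]{DM}, it then contains one for every $\nu$ that is at least the size of the matrices in $\mathcal X$.
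\end{proof}

\subsection{Extension of sections}
Let $T$ be a smooth irreducible variety. We call an open substack $\cU\subset\cM\times T$ \emph{big} if, for every $E\in\cM(k)$, its complement meets $\{E\}\times T$ in codimension at least two. Bigness is preserved by pullback along smooth morphisms $T'\to T$.

\begin{lemma}[Extension]\label{lem:extension}
Let $\cU$ be big and let $\mathcal A$ be a line bundle on $\cM\times T$. Then every section of $\mathcal A$ over $\cU$ extends uniquely to $\cM\times T$. If $\mathcal A|_\cU$ is trivial, then so is $\mathcal A$.
\end{lemma}

\begin{proof}
Let $S\to\cM$ be smooth, with $S$ of finite type. Since fibre dimension is constructible, the codimension condition holds over all points of $S$. The map $S\times T\to S$ is flat with regular fibres. By the depth formula \cite[IV, 6.3.1]{EGA}, the scheme $S\times T$ therefore has depth at least two at every point outside the preimage of $\cU$. So sections extend uniquely on $S\times T$, and by uniqueness the extensions descend. For the last claim, extend a trivialisation and its inverse.
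\end{proof}

\section{Semiampleness of determinant line bundles}\label{sec:semiample}

\subsection{Flat restriction to varying curves}
Let $A_1,\dots,A_l$ be very ample line bundles on $X$, and let $\bA=\prod H^0(X,A_i)$, regarded as an affine space.

\begin{lemma}[Regular sequences form a big open set]\label{lem:big}
Let $l\le d$. The pairs $(E,s)$ such that $s$ is $E$-regular form a big open substack $\cU\subset\cM\times\bA$. The sheaves $E|_{Y_s}$ form a flat family $\cE'$ over $\cU$, and
\[
\lambda_{\cE'}(w)\cong\lambda\Bigl(w\cdot\prod\nolimits_i(1-[A_i^{-1}])\Bigr)\Big|_\cU\qquad\text{for } w\in K(X).
\]
\end{lemma}

\begin{proof}
For a map of flat families, injectivity on the fibre is an open condition, and the cokernel is flat where it holds. Applying this $l$ times gives openness, flatness, and the formula.

Fix $E$. Let $B_i\subset\bA$ be the locus where $(s_1,\dots,s_{i-1})$ is $E$-regular but $s_i$ is a zero-divisor on $E_{i-1}=E/(s_1,\dots,s_{i-1})E$. The second condition says that $s_i$ vanishes at an associated point of $E_{i-1}$. For any given $(s_1,\dots,s_{i-1})$, this is a condition of codimension at least one on $s_i$. For general $(s_1,\dots,s_{i-1})$, the sheaf $E_{i-1}$ is pure of dimension $d-i+1\ge1$. In that case $s_i$ must vanish on one of finitely many positive-dimensional subvarieties, and this has codimension at least two because $A_i$ separates points. Hence $B_i$ has codimension at least two in $\bA$.
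\end{proof}

\subsection{Class computations}
The next lemma is a form of the classical construction of resultants, cf.~\cite{KM}.

\begin{lemma}\label{lem:chow}
The line bundle $\cC$ is globally generated, and $\lambda(h^j)$ is trivial for $j\ge d+2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:big} with $l=d$ and $A_i=\cO_X(1)$. Then $\cE'$ is a flat family of zero-dimensional sheaves. For $s_0\in H^0(X,\cO_X(1))$, the determinant of $s_0\colon\mathrm{pr}_*\cE'(-1)\to\mathrm{pr}_*\cE'$ is a section of $\cC$ over $\cU$. Extend it by Lemma~\ref{lem:extension} and restrict it to $\cM\times\{s\}$. For a given $E$ and general $(s,s_0)$, the resulting section does not vanish at $E$.

Now let $j\ge d+2$. In $\cM\times H^0(X,\cO_X(1))^{j}$, the open condition $Y_s\cap\Supp E=\emptyset$ fails in codimension at least $j-d\ge2$ for each $E$. Where it holds, the Koszul complex of $s$ on the universal family is exact, and so it trivialises $\lambda(h^j)$. Apply Lemma~\ref{lem:extension}.
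\end{proof}

\begin{lemma}\label{lem:class}
Let $v\in K(X)$ satisfy $v\equiv-pr\eta\pmod J$ with $p\in\mathbb Z$, and $\chi(E\cdot v)=0$ for $E$ in $\cM$. Then $\lambda(v)\cong\cL_0^{p}\otimes\cC^{q}$ for some $q\in\mathbb Z$.
\end{lemma}

\begin{proof}
The class $w=v-pu$ lies in $J$ and satisfies $\chi(E\cdot w)=0$. In case (A) it is therefore the class of a zero-cycle of degree zero. The determinant of the universal family has the form $\mathcal A\boxtimes\Lambda$, so $\lambda([\cO_x])\cong\mathcal A$ for every point $x$, and $\lambda(w)$ is trivial. In case (B) the coefficient of $h^d$ in $w$ vanishes, and Lemma~\ref{lem:chow} applies.
\end{proof}

\subsection{Semiampleness}\label{subsec:sections}
Choose $a_i$ with $A_i=\cO_X(a_iH_i)$ very ample, and apply Lemma~\ref{lem:big} with $l=d-1$. The family $\cE'$ consists of one-dimensional sheaves on $X$, with some Hilbert polynomial $P'$. Take $m\gg n\gg0$ as in Proposition~\ref{prop:theta} for $(X,\cO_X(1))$. Since $\cU$ is of finite type, we may assume that $H^1$ vanishes on all fibres of $\cE'(n)$ and $\cE'(m)$. A map $\delta$ of size $(\alpha,\beta)$ then induces a map between two vector bundles of equal rank on $\cU$. Its determinant is a section over $\cU$ of $\lambda(v)$, where
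\begin{equation}\label{eq:v}
v=y\cdot\bigl(\beta[\cO_X(m)]-\alpha[\cO_X(n)]\bigr)\equiv-a(\alpha-\beta)\eta\pmod J,\qquad \chi(E\cdot v)=0 .
\end{equation}
We extend this section by Lemma~\ref{lem:extension} and restrict it to $\cM\times\{s\}$. This gives
\[
\theta_{\delta,s}\in H^0(\cM,\lambda(v)),
\]
whose value at $E$ is $\theta_\delta(E|_{Y_s})$ whenever $s$ is $E$-regular.

\begin{prop}\label{prop:sections}
Let $E\in\cM(k)$ and let $\ell$ be a prime number. There are integers $p>0$ and $q$, with $\ell\nmid p$, and a section of $\cL_0^p\otimes\cC^q$ on $\cM$ that does not vanish at $E$.
\end{prop}

\begin{proof}
By Remark~\ref{rem:curve} we can choose the $a_i$ prime to $\ell$, and an $E$-regular $s$ such that $E|_{Y_s}$ is semistable.

\emph{Case} (B). By Proposition~\ref{prop:theta}(2) we have $\theta_{\delta,s}(E)\ne0$ for some $\delta$ of size $(\nu P'(m),\nu P'(n))$, where $\nu$ and $m-n$ can be taken prime to $\ell$. The leading coefficient of $P'$ is $ar$. By \eqref{eq:v} and Lemma~\ref{lem:class}, the claim holds with $p=a^2\nu(m-n)$.

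\emph{Case} (A). Here $Y=Y_s$ is a smooth irreducible curve. Apply Proposition~\ref{prop:theta}(2) on $Y$, to a very ample line bundle whose degree $b$ is prime to $\ell$. Again take $\nu$ and $m-n$ prime to $\ell$. Since $\alpha>\beta$ and $Y$ is a curve, a general $\delta$ is surjective. Its kernel $W$ is a vector bundle of rank $rb\nu(m-n)$ on $Y$ with $H^*(Y,E|_Y\otimes W)=0$.

Deformations of a vector bundle along with a smooth curve are unobstructed. So there are a smooth morphism $T\to\bA$ with $T$ irreducible, a point $\tau\in T$ over $s$, and a vector bundle $\mathcal W$ on the induced family of curves $\mathcal Y\subset T\times X$, such that $\mathcal Y\to T$ is smooth and $\mathcal W_\tau=W$. With $\cE$ the universal family, consider the perfect complex
\[
\mathcal K=R\,\mathrm{pr}_*(\cE\otimes^L\mathcal W)
\]
of rank zero on $\cM\times T$. Over the preimage of $\cU$, which is big, it computes the cohomology of the flat family $\cE'\otimes\mathcal W$ of one-dimensional sheaves. There it is locally a map between two vector bundles of equal rank, placed in degrees $0$ and $1$. The determinants of these maps define a section of $(\det\mathcal K)^{-1}$ which is non-zero at $(E,\tau)$.

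Extend this section by Lemma~\ref{lem:extension} and restrict it to $\cM\times\{\tau\}$. We obtain a section of $\lambda(-[W])$ that does not vanish at $E$. Since $[W]\equiv a\operatorname{rk}(W)\,\eta\pmod J$, Lemma~\ref{lem:class} gives the claim with $p=ab\nu(m-n)$.
\end{proof}

\begin{thm}[Semiampleness]\label{thm:semiample}
There are positive integers $t_0$ and $m_0$ such that $\cL_{t_0}^m$ is globally generated on $\cM$ for every $m\ge m_0$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:sections} and quasi-compactness, $\cM$ has a finite open cover with the following property. For each member of the cover there are finitely many global sections of line bundles $\cL_0^{p_j}\otimes\cC^{q_j}$ that have no zero on it, where $p_j>0$ and $\gcd_j(p_j)=1$. Choose $t_0$ with $t_0p_j\ge q_j$ for all pairs that occur. As $\cC$ is globally generated, the global sections of $\cL_{t_0}^{p_j}$ generate it on the corresponding member. Every large integer is a non-negative integral combination of the $p_j$ belonging to that member.
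\end{proof}

\section{A projective moduli scheme for slope-semistable sheaves}\label{sec:construction}

\subsection{Compactness and finiteness}
Let $V\supset k$ be a discrete valuation ring with fraction field $K$. A \emph{model} of a semistable sheaf on $X_K$ is a $V$-flat extension whose closed fibre is semistable.

\begin{thm}[Langton]\label{thm:langton}
If $V$ is the local ring of a point of a smooth curve over $k$, then every semistable sheaf on $X_K$ has a model.
\end{thm}

This is \cite{Lt}. See \cite[Thm.~4.1]{GT} and \cite[Thm.~4.1]{MPT} for multipolarisations, and \cite[Thm.~2.B.1]{HL} for pure sheaves. The last reference gives an extension $\cE$ whose closed fibre is semistable modulo small subsheaves. To make the closed fibre pure, replace $\cE$ by the intersection of $\cE_K$ with the $S_2$-hull of $\cE$. This changes the closed fibre only in dimension at most $d-2$.

\begin{lemma}[Closed images]\label{lem:closed}
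Let $T$ be a Noetherian $k$-scheme. Every $\bG$-invariant closed subset $Z\subset R\times T$ has closed image in $T$.
\end{lemma}

\begin{proof}
We may assume that $T$ is affine. Then $Z$ is pulled back from an invariant closed subset over a scheme of finite type. Images commute with base change, so we may assume that $T$ is of finite type.

The image of $Z$ is constructible. If a closed point $\tau$ lies in its closure, there is a local ring $V$ of a smooth curve, and a point of $Z(K)$ whose image in $T(K)$ extends to a $V$-point through $\tau$. Take a model of the corresponding sheaf. It belongs to $\cM(V)$; in case (A) this uses that the Picard scheme is separated. Since $V$ is local, the model comes from a point of $R(V)$. We obtain a $V$-point of $R\times T$ whose generic point is a $\bG(K)$-translate of the given one. It therefore lies in $Z$, and its closed point maps to $\tau$.
\end{proof}

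If $R\to S$ is an invariant morphism to a separated scheme and $T$ is an $S$-scheme, the lemma also applies to $R\times_ST$, which is closed in $R\times T$. Over $\mathbb C$, the following statement is part of Pavel's equivariant Stein factorisation \cite{Pa}.

\begin{lemma}[Finiteness]\label{lem:finite}
Let $f\colon\cM\to S$ be a morphism to a separated $k$-scheme of finite type. Then $f_*\cO_\cM$ is coherent.
\end{lemma}

\begin{proof}
Let $\Spec A\subset S$ be open. We show that $H^0(\cZ,\cO_\cZ)$ is a finite $A$-module for every closed substack $\cZ=[Z/\bG]$ of $f^{-1}(\Spec A)$. Let $\cZ$ be a minimal counterexample.

Suppose that a non-zero $g\in H^0(\cZ,\cO_\cZ)$ has non-zero annihilator $\mathcal I\subset\cO_\cZ$. Then the exact sequence
\[
0\to\cO_\cZ/\mathcal I\xrightarrow{\;g\;}\cO_\cZ\to\cO_\cZ/(g)\to0
\]
contradicts minimality. So every non-zero $g$ is a non-zero-divisor, and $H^0(\cZ,\cO_\cZ)$ embeds into the residue field $K$ of a generic point of $Z$.

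By Lemma~\ref{lem:closed}, applied to the graph of $g$, the image of $g\colon Z\to\bP^1_A$ is closed. It avoids the section at infinity, so it is finite over $A$. Hence $g\in K$ is integral over $A$. The integral closure of $A$ in the finitely generated field $K$ is a finite $A$-module, and we have a contradiction.
\end{proof}

\subsection{Construction of the moduli scheme}
By Theorem~\ref{thm:semiample} and Lemma~\ref{lem:chow}, finitely many sections of $\cL_{t_0}^{m_0}$, $\cL_{t_0}^{m_0+1}$ and $\cC$ define a morphism $f$ from $\cM$ to a product $S$ of three projective spaces. We define
\[
M=\Spec_S(f_*\cO_\cM),\qquad \Phi\colon\cM\to M .
\]
By Lemma~\ref{lem:finite}, $M$ is finite over $S$, hence projective. By construction
\begin{equation}\label{eq:stein}
\Phi_*\cO_\cM=\cO_M .
\end{equation}
So $\Phi$ has dense image, and it is surjective by Lemma~\ref{lem:closed}. For every line bundle $L$ on $M$ we have $\Phi_*\Phi^*L=L$. Thus $\Phi^*$ is injective on Picard groups, and $H^0(\cM,\Phi^*L)=H^0(M,L)$.

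\begin{proof}[Proof of the Main Theorem, part \textup{(1)}]
Let $L'$, $L''$ and $\overline\cC$ be the pullbacks to $M$ of the three hyperplane bundles. For $t\in\mathbb Z$ put
\[
L_t=L''\otimes(L')^{-1}\otimes\overline\cC^{\,t-t_0}.
\]
Then $\Phi^*L_t\cong\cL_t$. Injectivity of $\Phi^*$ gives
\[
L_t^{2m_0+1}\cong L'\otimes L''\otimes\overline\cC^{\,(2m_0+1)(t-t_0)},
\]
which is ample for $t>t_0$. The section rings of $L_t$ and $\cL_t$ coincide.
\end{proof}

\subsection{Connectedness of the fibres}
Let $\kappa\supset k$ be a field. Suppose that a semistable sheaf $E$ on $X_\kappa$ has a finite filtration whose non-zero factors $G_i$ are semistable of slope $\mu(E)$. We then write $E\sim\bigoplus G_i$, and we let $\sim$ denote the equivalence relation generated in this way.

If $E\in\cM(\kappa)$, the Rees construction gives a family in $\cM(\bA^1_\kappa)$ which is constant with fibre $E$ away from the origin, and which has fibre $\bigoplus G_i$ at the origin. Every morphism from $\cM$ to a separated scheme is constant on this family. In particular,
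\begin{equation}\label{eq:sim}
\text{if $E\sim E'$, then $E$ and $E'$ lie in one connected component of one fibre of $\Phi$.}
\end{equation}

\begin{lemma}[Comparison of limits]\label{lem:limits}
Let $V\supset k$ be any discrete valuation ring, with uniformiser $\pi$ and fraction field $K$. Let $\cE$ be a model of a semistable sheaf $E$ on $X_K$.
\begin{enumerate}
\item If $\cE'$ is another model of $E$, then $\cE/\pi\sim\cE'/\pi$.
\item If $E$ has a filtration whose factors are semistable of slope $\mu(E)$ and have models $\cN_1,\dots,\cN_l$, then $\cE/\pi\sim\bigoplus\cN_i/\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Inside $E$, put $\cE_j=\cE\cap\pi^{-j}\cE'$ for $j\in\mathbb Z$. These are flat extensions of $E$. We have $\cE_j=\cE$ for $j\gg0$ and $\cE_j\cong\cE'$ for $j\ll0$. The natural map
\[
\cE_j/\pi\longrightarrow\cE/\pi\ \oplus\ (\pi^{-j}\cE')/\pi
\]
is injective, and its target is semistable with the same slope as its source. So each $\cE_j$ is a model.

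We have $\pi\cE_{j+1}\subset\cE_j\subset\cE_{j+1}$. With $G=\cE_j/\pi\cE_{j+1}$ and $G'=\cE_{j+1}/\cE_j$, this gives exact sequences
\[
0\to G\to\cE_{j+1}/\pi\to G'\to0,\qquad 0\to G'\to\cE_j/\pi\to G\to0 .
\]
Each of $G$ and $G'$ is both a subsheaf and a quotient of a semistable sheaf of slope $\mu(E)$. So each is zero or semistable of that slope. Hence $\cE_j/\pi\sim G\oplus G'\sim\cE_{j+1}/\pi$.

(2) The formation of $\Ext^1$ on $X_V$ commutes with inverting $\pi$. Multiplying an extension class over $K$ by a power of $\pi$ does not change the isomorphism class of its middle term. By induction on $l$, the sheaf $E$ therefore has a model $\cE'$ that is a successive extension of the $\cN_i$. Then $\cE'/\pi\sim\bigoplus\cN_i/\pi$, and (1) applies.
\end{proof}

\begin{thm}[Connectedness]\label{thm:connected}
For every closed point $o\in M$, the fibre $R_o$ of $R\to M$ is connected.
\end{thm}

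\begin{proof}
Suppose that $R_o=Z_1\sqcup Z_2$, with $Z_1$ and $Z_2$ closed and non-empty. Since $\bG$ is connected, both are invariant.

\emph{Step 1: an irreducible branch meets both pieces.}
Let $A$ be the completed local ring of $M$ at $o$, and let $R_A=R\times_M\Spec A$. By \eqref{eq:stein} and flat base change, the ring of invariant functions on $R_A$ is $A$. Idempotents are invariant, so $R_A$ is connected. By Lemma~\ref{lem:closed}, every non-empty invariant closed subset of $R_A$ meets $R_o$. This applies in particular to the irreducible components.

Let $W_i$ be the union of the irreducible components of $R_A$ that meet $Z_i$. Then $R_A=W_1\cup W_2$. So $W_1\cap W_2$ is non-empty, and hence it meets $R_o$. It follows that some irreducible component $T$ of $R_A$ meets both $Z_1$ and $Z_2$. Give $T$ the reduced structure, and let $K$ be its function field.

\emph{Step 2: flattening.}
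Choose an integral projective $A$-scheme $\overline T$ that contains $T$ as an open subscheme. Let $\rho\in R(K)$ be given by the generic point of $T$. The closure of the orbit $\bG_K\cdot\rho\subset R_K$ in $\overline T\times_MR$ is an integral scheme of finite type over $\overline T$. By the flattening theorem \cite[I, Thm.~5.2.2]{RG}, there is a blow-up $T'\to\overline T$ such that the closure
\[
\Gamma\subset T'\times_MR
\]
of the same orbit is flat over $T'$. The set $\Gamma$ is invariant, so $\Gamma\to T'$ is surjective by Lemma~\ref{lem:closed}.

Let $B_i\subset T'$ be the image of the part of $\Gamma$ that lies over $Z_i\subset R$. The sets $B_1$ and $B_2$ cover the closed fibre $T'_o$, and they are closed by Lemma~\ref{lem:closed}. They are non-empty, because $\Gamma$ contains the graph of $T'\times_{\overline T}T\to T\to R$, and the first of these two maps is surjective. Now $T'$ is connected and proper over the complete local ring $A$, so $T'_o$ is connected. Hence $B_1\cap B_2\ne\emptyset$. This gives a point
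\[
w\in\Gamma\times_{T'}\Gamma
\]
whose two images in $R$ lie in $Z_1$ and $Z_2$, respectively.

\emph{Step 3: two models of one sheaf.}
The scheme $\Gamma\times_{T'}\Gamma$ is flat over $T'$, so its generic fibre is dense. In that fibre, the image of $\bG_K\times_K\bG_K$ under $(g_1,g_2)\mapsto(g_1\rho,g_2\rho)$ is dense. Let $K'$ be the function field of $\bG_K\times_K\bG_K$. Then $w$ is a specialisation of the resulting $K'$-point. By \cite[II, 7.1.7]{EGA}, this specialisation is realised by a discrete valuation ring $V$ with fraction field $K'$.

The two projections to $R$ give two families over $V$. Their generic fibres lie in one orbit, so they are models of one sheaf. Their closed fibres lie in $Z_1$ and in $Z_2$. This contradicts Lemma~\ref{lem:limits}(1) and \eqref{eq:sim}.
\end{proof}

\section{Geometry of the moduli scheme}\label{sec:geometry}

\subsection{The triple of a semistable sheaf}
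Let $F$ be polystable and reflexive. For each Hilbert polynomial, the corresponding part of $\Quot(F)_C$ is a fibre of the Quot-to-Chow morphism \cite{Fo}, so it is projective. The group $\operatorname{Aut}(F)$ is a product of general linear groups. It is connected, so it preserves every connected component of $\Quot(F)_C$. These components therefore depend only on the isomorphism class of $F$.

If $N$ is pure of dimension $d$ and $N\dd$ is polystable, let $[N]$ be the triple that contains the quotient $N\dd\to N\dd/N$. Every triple has this form. Triples of the same slope can be added by the rule $[N]+[N']=[N\oplus N']$. This is well defined because a product of connected sets is connected.

\begin{lemma}\label{lem:gamma}
For a semistable sheaf $E$, the triple $\gamma(E)=[\gr E]$ does not depend on the Jordan--H\"older filtration. If $E\sim E'$, then $\gamma(E)=\gamma(E')$. If $N\dd$ is polystable, then $\gamma(N)=[N]$.
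\end{lemma}

\begin{proof}
Suppose that $N\dd=F'\oplus F''$ is polystable. Put $N'=N\cap F'$ and $N''=N/N'\subset F''$. As $\tau\to0$, the subsheaves $(\tau\,\mathrm{id}_{F'}\oplus\mathrm{id}_{F''})(N)$ have flat limit $N'\oplus N''$. For $\tau\neq0$ the quotient is isomorphic to $N\dd/N$, which is an extension of $F''/N''$ by $F'/N'$. So the cycle is the same for all $\tau$, including $\tau=0$. Hence
\begin{equation}\label{eq:split}
[N]=[N']+[N''].
\end{equation}

We prove the first claim by induction on $r(E)$. Let $E_1$ and $E_1'$ be the first terms of two Jordan--H\"older filtrations. By induction, the two triples are $[E_1]+\gamma(E/E_1)$ and $[E_1']+\gamma(E/E_1')$, where zero sheaves are omitted. So we may assume $E_1\ne E_1'$. Both subsheaves are stable and saturated. Therefore $E_1\to E/E_1'$ is non-zero, and hence injective.

Let $N$ be the saturation of $E_1\oplus E_1'$ in $E$. By semistability of $E$, the quotient $N/(E_1\oplus E_1')$ is small. So $N\dd=E_1\dd\oplus(E_1')\dd$, and $N$ meets the two summands in $E_1$ and $E_1'$. By \eqref{eq:split},
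\[
[E_1]+[N/E_1]=[N]=[E_1']+[N/E_1'] .
\]
The sheaves $N/E_1$ and $N/E_1'$ are stable. They are first terms of Jordan--H\"older filtrations of $E/E_1$ and $E/E_1'$. So both triples equal $[N]+\gamma(E/N)$.

The second claim follows by concatenating Jordan--H\"older filtrations. The third follows by repeated use of \eqref{eq:split}.
\end{proof}

\subsection{Separation properties}
We fix $t>t_0$.

\begin{lemma}[Curves in a Quot scheme]\label{lem:degree}
Let $B$ be a smooth connected projective curve, and let $F$ be polystable and reflexive. Let
\[
0\to\cN\to\cO_B\boxtimes F\to\cQ\to0
\]
be exact, where $\cQ$ is a flat family of small sheaves and $\cN\in\cM(B)$. The following are equivalent:
\begin{enumerate}
\item $\Phi(\cN_b)$ does not depend on $b$;
\item the pullback of $\cL_t$ to $B$ has degree zero;
\item the $(d-2)$-cycle of $\cQ_b$ does not depend on $b$.
\end{enumerate}
\end{lemma}

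\begin{proof}
The first two conditions are equivalent because $L_t$ is ample. For $w\in K(X)$, Riemann--Roch on $B$ gives
\[
\deg\lambda_\cN(w)=-\deg\lambda_\cQ(w)=-\chi(B\times X,\cQ\cdot w)+\chi(\cQ_b\cdot w)\,\chi(\cO_B).
\]
Since $\dim\cQ\le d-1$, the right side vanishes for $w\in J$. Also $\chi(\cQ_b\cdot\eta)=0$. Let $\sum m_jW_j$ be the $(d-1)$-cycle of $\cQ$ on $B\times X$. The degree of $\cL_t$ on $B$ is then
\[
r\,\chi(B\times X,\cQ\cdot\eta)=r\sum m_j\,\bigl(H_1\cdots H_{d-1}\cdot\mathrm{pr}_{X*}W_j\bigr).
\]
This is zero if and only if every $W_j$ has image of dimension $d-2$ in $X$, that is, if and only if every $W_j$ is a product $B\times W_j'$.

By flatness, each $W_j$ dominates $B$, and the cycle of $\cQ_b$ is the fibre of $\sum m_jW_j$ over $b$. If all $W_j$ are products, this cycle is constant. Conversely, if it is constantly equal to $C$, then every $W_j$ lies in $B\times\Supp C$, and so it is a product.
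\end{proof}

\begin{lemma}[Restriction to curves]\label{lem:Sequiv}
Suppose that $\Phi(E)=\Phi(E')$. Let $s$ be as in Section~\ref{subsec:sections} and regular for $E$ and $E'$. If $E|_{Y_s}$ and $E'|_{Y_s}$ are semistable, then they are S-equivalent.
\end{lemma}

\begin{proof}
Take the maps $\delta_j$ from Proposition~\ref{prop:theta}(1), and put $\theta_j=\theta_{\delta_j,s}\in H^0(\cM,\lambda(v))$. By \eqref{eq:v} and Lemma~\ref{lem:class}, $\lambda(v)^r$ is a product of powers of $\cL_0$ and $\cC$. So this line bundle and all its sections are pulled back from $M$. We may assume $\theta_0(E)\ne0$. Then $\theta_0^r(E')\ne0$, and the functions $\theta_j/\theta_0=\theta_j\theta_0^{r-1}/\theta_0^r$ take equal values at $E$ and $E'$. Now apply Proposition~\ref{prop:theta}(1).
\end{proof}

\begin{prop}[Contracted curves]\label{prop:rigid}
Let $B$ be a smooth connected curve, and let $\cE\in\cM(B)$ be a family on which $\Phi$ is constant. Then $\gamma(\cE_b)$ does not depend on $b\in B(k)$.
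\end{prop}

\begin{proof}
Let $K=k(B)$. After replacing $B$ by a finite cover, we may assume that $\cE_K$ has a Jordan--H\"older filtration with geometrically stable factors $G_1,\dots,G_l$. Over a dense affine open subset $B^\circ\subset B$, it extends to a filtration whose factors $\cG_i$ are flat families of stable sheaves. Fix $b_0\in B^\circ$ and put $F_j=(\cG_{j,b_0})\dd$.

\emph{Step 1: choice of a curve in $X$.}
We lift homomorphisms from a curve, as in \cite[Lem.~5.4]{GT}. Choose $s$ successively as in Remark~\ref{rem:curve}, for the sheaves $\cG_{j,b_0}$ and $F_j$, and write $Y=Y_s$. We may assume that $Y$ avoids the supports of the small sheaves $F_j/\cG_{j,b_0}$, so that $F_j|_Y=\cG_{j,b_0}|_Y$. We claim that we can also make the maps
\begin{equation}\label{eq:lift}
\Hom(\cG_{i,b},F_j)\longrightarrow\Hom(\cG_{i,b},F_j|_Y)
\end{equation}
surjective for all $i$, $j$ and all $b\in B^\circ$.

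To see this, fix presentations $\cO(-n_1)^{\oplus}\to\cO(-n_0)^{\oplus}\to\cG_i\to0$ on $B^\circ\times X$. Suppose that $s_1,\dots,s_{e-1}$ have been chosen, where $e\le d-1$, and let $F'$ be the restriction of $F_j$ to their zero scheme. It is pure of dimension at least two and satisfies $S_2$. So it has depth at least two at all closed points of its support. Put $F''=F'(-a_eH_e)$. By the Enriques--Severi--Serre lemma \cite[nos.~74--76]{Se}, we have $H^0(F''(n_1))=H^1(F''(n_0))=0$ for $a_e\gg0$. The presentations then give $\Ext^1(\cG_{i,b},F'')=0$ for all $b\in B^\circ$. So every map $\cG_{i,b}\to F'/s_eF'$ lifts to $F'$. This proves the claim.

\emph{Step 2: the generic factors embed into constant sheaves.}
For $b$ near $b_0$, the sequence $s$ is regular for all $\cG_{i,b}$, and their restrictions to $Y$ are stable. By Remark~\ref{rem:curve}, these restrictions are the Jordan--H\"older factors of the semistable sheaf $\cE_b|_Y$. By Lemma~\ref{lem:Sequiv}, each $\cG_{i,b}|_Y$ is therefore isomorphic to some $F_j|_Y$.

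By \eqref{eq:lift}, for each $i$ there is an index $j(i)$ such that $\Hom(\cG_{i,b},F_{j(i)})\ne0$ for infinitely many $b$. By semicontinuity there is a non-zero map $G_i\to F_{j(i)}\otimes K$. Both sheaves are stable of the same slope, so this map is injective with small cokernel.

\emph{Step 3: conclusion.}
Let $\overline B$ be the smooth completion of $B$. Since Quot schemes are proper, $G_i$ extends to a subsheaf $\cN_i\subset\cO_{\overline B}\boxtimes F_{j(i)}$ whose quotient is a flat family of small sheaves. All fibres of $\cN_i$ are stable. Put $\cN=\bigoplus\cN_i$ and $F=\bigoplus F_{j(i)}$. Lemma~\ref{lem:limits}(2), applied to $V=\cO_{B,b}$, gives
\[
\cE_b\sim\cN_b\qquad\text{for every } b\in B(k).
\]
In particular $\cN\in\cM(\overline B)$. By \eqref{eq:sim}, the point $\Phi(\cN_b)$ is constant on $B$, and hence on $\overline B$. By Lemma~\ref{lem:degree}, the cycle $C$ of $F/\cN_b$ is constant. So the connected curve $\overline B$ maps into $\Quot(F)_C$, and the triple $[\cN_b]$ is constant. Finally $\gamma(\cE_b)=\gamma(\cN_b)=[\cN_b]$ by Lemma~\ref{lem:gamma}.
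\end{proof}

\begin{proof}[Proof of the Main Theorem, part \textup{(2)}]
Suppose that $\Phi(E)=\Phi(E')=o$. By Theorem~\ref{thm:connected}, $R_o$ is a connected scheme of finite type. So points of $R_o$ that represent $E$ and $E'$ are joined by a chain of images of smooth connected curves. Proposition~\ref{prop:rigid} gives $\gamma(E)=\gamma(E')$.

Conversely, let $\gamma(E)=\gamma(E')=(F,C,Z)$. The quotients $F/\gr E$ and $F/\gr E'$ are joined by a chain of projective curves in $Z$. By Lemma~\ref{lem:degree} and \eqref{eq:sim},
\[
\Phi(E)=\Phi(\gr E)=\Phi(\gr E')=\Phi(E').
\]
Every triple $[N]$ with $N\in\cM(k)$ occurs, since $\gamma(N)=[N]$.
\end{proof}

\begin{ex}\label{ex:abelian}
Let $X$ be an abelian threefold. Take a smooth irreducible curve $C\subset X$ and $\xi\in\Pic^0(X)$ such that $\xi^2|_C$ is non-trivial. The sheaves
\[
E_+=(\mathcal I_C\otimes\xi)\oplus\xi^{-1},\qquad E_-=\xi\oplus(\mathcal I_C\otimes\xi^{-1})
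\]
have the same hull $F=\xi\oplus\xi^{-1}$ and the same cycle $C$. They lie in one connected family with trivial determinant, obtained by varying $\xi$.

Let $Q$ be a quotient of $F$ with cycle $C$ and $\chi(Q)=\chi(\cO_C)$. Modulo its maximal zero-dimensional subsheaf, $Q$ is a line bundle of degree at most zero on $C$, and a quotient of $F|_C$. So the degree is zero, the zero-dimensional subsheaf vanishes, and $F\to Q$ is one of the two projections onto $\xi^{\pm1}|_C$. The fibre of the Quot-to-Chow morphism thus consists of two points. By part (2), $E_+$ and $E_-$ define different points of $M$.
\end{ex}

\subsection{Universal properties}

\begin{proof}[Proof of the Main Theorem, parts \textup{(3)} and \textup{(4)}]
Let $\Psi$ be as in (3). By part (2), it is constant on the $k$-points of each fibre of $\Phi$. For an affine open subset $U'\subset M'$, put
\[
U=M\setminus\Phi\bigl(\cM\setminus\Psi^{-1}(U')\bigr).
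\]
This is open by Lemma~\ref{lem:closed}. The open substacks $\Phi^{-1}(U)$ and $\Psi^{-1}(U')$ have the same $k$-points, so they are equal. The restriction of $\Psi$ to this substack corresponds to a ring homomorphism
\[
\cO(U')\to\cO(\Phi^{-1}(U))=\cO(U),
\]
where we use \eqref{eq:stein}. So it factors uniquely through $U$. Since $\Phi$ is surjective, the sets $U$ cover $M$, and any factorisation $\psi$ maps $U$ into $U'$. The local factorisations therefore glue to a unique $\psi$.

Now let $M'$ be projective, with $\Psi^*L'\cong\cL_t^{N'}$ and $L'$ ample. Since $M'$ is separated, $\Psi(E)=\Psi(\gr E)$. By Lemma~\ref{lem:degree}, $\Psi$ contracts every projective curve in $\Quot(F)_C$. So $\Psi(E)$ depends only on $\gamma(E)$. The isomorphism $\psi^*L'\cong L_t^{N'}$ follows from the injectivity of $\Phi^*$. This proves (3).

The stable reflexive sheaves form an open substack $\cM^\circ\subset\cM$, by Proposition~\ref{prop:bounded} and the openness of $S_2$ in flat families of pure sheaves \cite[IV, 12.2.1]{EGA}. Let $E\in\cM^\circ(k)$ and suppose that $\Phi(E')=\Phi(E)$. By (2), $\gr E'$ is a subsheaf of $E$ with the same Hilbert polynomial. So $\gr E'\cong E$, and hence $E'\cong E$. It follows as above that $\cM^\circ=\Phi^{-1}(M^\circ)$ for an open subscheme $M^\circ\subset M$, whose $k$-points are the isomorphism classes in $\cM^\circ(k)$. The proof of (3), applied over $M^\circ$, shows that every morphism from $\cM^\circ$ to a scheme factors uniquely through $M^\circ$. This proves (4).
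\end{proof}

\begin{rem}
The hypothesis on $\Psi$ in (3) cannot be omitted. For ideal sheaves of finite subschemes of a smooth surface, $\cM$ maps to the Hilbert scheme, whereas $\Phi$ remembers only the zero-cycle.
\end{rem}

\subsection{Comparison with the space of Greb and Toma}

\begin{proof}[Proof of the Corollary]
The triple $(M_{red},L_0|_{M_{red}},1)$ satisfies condition (1) of the Main Theorem of \cite{GT}. By part (2) of that theorem and its proof, $N$ divides $1$, and there is a morphism $\psi\colon M^{\mu ss}\to M_{red}$ compatible with the classifying morphisms.

The map $\psi$ is surjective because $\Phi$ is. Every point of $M^{\mu ss}$ is represented by a sheaf, by its construction and \cite[Prop.~4.2]{GT}. If two sheaves have the same image in $M$, they have the same triple by part (2) of our Main Theorem. They then define the same point of $M^{\mu ss}$ by \cite[Prop.~5.8]{GT}. So $\psi$ is bijective, and the points of $M^{\mu ss}$ are the triples. A bijective morphism of complex projective varieties whose source is weakly normal is the weak normalisation of its target.
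\end{proof}

\end{document}
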